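# Sharp exponents for metric embeddings into $\mathbb R^d$

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study how well the least distortion of an embedding of an $n$-point metric space into $\mathbb R^d$ can be approximated, for fixed $d$. Matoušek and Sidiropoulos proved NP-hardness for the factor $n^{1/(22d-10)-\varepsilon}$. We show that for $d\ge3$ it is NP-hard to tell constant distortion from distortion $n^{1/\lceil 2(d-1)/3\rceil-\varepsilon}$. In the plane we obtain the factor $n^{1/2-\varepsilon}$. If the shortest vector problem has no polynomial-time approximation within a polynomial factor, the exponent for $d\ge 3$ improves to $1/\lceil d/2\rceil$.

We also show that every $n$-point metric space embeds in $\mathbb R^d$ with distortion $O(n^{1/\lceil d/2\rceil+\varepsilon})$, in randomized polynomial time. This determines the worst-case exponent in odd dimensions. It also shows that our NP-hardness exponent is optimal for $d=3,4,5,7$, and that our lattice-based exponent is optimal for all $d\ge3$.

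## 1 Introduction

An injective map between metric spaces has *distortion* $D$ if $D$ is the product of its Lipschitz constant and that of its inverse. For a finite metric space $X$, let $c_d(X)$ be the infimum of the distortions of maps $X\to\mathbb R^d$. Throughout, $d$ is fixed and $n=|X|$.

Matoušek [Mat] proved that $c_d(X)=O(n^{2/d}\log^{3/2}n)$, by a randomized polynomial-time construction, and that some spaces require $\Omega(n^{1/\lceil d/2\rceil})$. For odd $d\geq3$ the exponents differ; in $\mathbb R^3$ they are $2/3$ and $1/2$.

Matoušek and Sidiropoulos [MS] showed that approximating $c_d(X)$ within $n^{1/(22d-10)-\varepsilon}$ is NP-hard for $d\ge2$. For $d\ge3$ they also showed that it is NP-hard to distinguish constant distortion from distortion $n^{c/d}$, with an unspecified constant $c>0$. To our knowledge, none of these exponents has been improved since.

**NP-hardness.** Our first result strengthens both hardness theorems of [MS].

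**Theorem 1.1**

(i) *For every $d\ge3$ there is a constant $D_0$ such that, for every $\varepsilon>0$, it is NP-hard to distinguish spaces with $c_d(X)\le D_0$ from spaces with $c_d(X)\ge n^{1/\lceil 2(d-1)/3\rceil-\varepsilon}$.*

(ii) *For every $\varepsilon>0$, it is NP-hard to distinguish spaces with $c_2(X)\le n^{1/2+\varepsilon}$ from spaces with $c_2(X)\ge n^{1-\varepsilon}$.*

The spaces in (i) are fine samples of $k$-dimensional polyhedra, with $k=\lceil 2(d-1)/3\rceil$. The obstruction to embedding is topological, so the polyhedron need not be enlarged as the target distortion $D$ grows. About $D^k$ points then suffice. We treat $d\ge4$, $d=3$ and $d=2$ in Sections 3, 4 and 5.

**A larger exponent from lattices.** In the problem $\mathrm{GapSVP}_\gamma$ we are given a basis of a lattice in $\mathbb Q^m$ and a number $r$. We must distinguish $\lambda_1\le r$ from $\lambda_1>\gamma r$, where $\lambda_1$ is the least Euclidean length of a nonzero lattice vector. A standard assumption in cryptography is that, for every constant $C$, no polynomial-time algorithm does this for $\gamma=m^C$.

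**Theorem 1.2** *For every $d\ge3$ there is a constant $D_0$ with the following property. If, for some $\varepsilon>0$, a polynomial-time algorithm distinguishes $c_d(X)\le D_0$ from $c_d(X)\ge n^{1/\lceil d/2\rceil-\varepsilon}$, then $\mathrm{GapSVP}_{m^C}$ can be solved in polynomial time for some constant $C$. The same holds for randomized algorithms.*

The proof, in Section 6, represents integers by linking numbers, which are bounded by a polynomial in the distortion.

**A matching upper bound.** No larger exponent is possible.

**Theorem 1.3** *For every odd $d=2k-1\ge3$ and every $\varepsilon>0$, every $n$-point metric space embeds in $\mathbb R^d$ with distortion $O(n^{1/k+\varepsilon})$. The embedding can be found in randomized polynomial time.*

In Section 7 we first deform the metric, by a factor of about $n^{1/k}$, into one that looks $(k-1)$-dimensional at every scale. We then embed the new metric by a quantitative general-position argument.

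The table lists the exponents of $n$, with $\varepsilon$ omitted.

| $d$ | 2 | 3 | 4 | 5 | 6 | 7 | 8 |
|---|---|---|---|---|---|---|---|
| $1/(22d-10)$, from [MS] | 1/34 | 1/56 | 1/78 | 1/100 | 1/122 | 1/144 | 1/166 |
| Theorem 1.1 | 1/2 | 1/2 | 1/2 | 1/3 | 1/4 | 1/4 | 1/5 |
| Theorem 1.2 | | 1/2 | 1/2 | 1/3 | 1/3 | 1/4 | 1/4 |
| upper bound now | 1 | 1/2 | 1/2 | 1/3 | 1/3 | 1/4 | 1/4 |
| upper bound of [Mat] | 1 | 2/3 | 1/2 | 2/5 | 1/3 | 2/7 | 1/4 |

Two gaps remain. For $d=6$ and $d\ge8$ we reach the optimal exponent only under the lattice assumption. For $d=2$ the exponent lies between $1/2$ and $1$, and we do not decide whether constant distortion is hard to tell from polynomial distortion.

**Related work.** *Hardness.* For the line, Bădoiu et al. [BCIS] proved hardness for a factor of about $n^{1/12}$. Edmonds et al. [ESZ] separated two constant distortions in the $\ell_\infty$ plane. From [MS] we take the use of Lipschitz extensions, the layers with punctures, and the problem NON-BETWEENNESS.

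*Embeddings of complexes.* Sampling a nonembeddable complex is the method of [Mat]. For $4\le d\le 3k/2+1$, embeddability of $k$-complexes in $\mathbb R^d$ is NP-hard by Matoušek, Tancer and Wagner [MTW]; see [ST, Alk] for almost embeddings. Section 3 uses their idea of expressing conflicts by Borromean tori, in a new construction that keeps the distortion bounded. Freedman and Krushkal [FK] used large linking numbers to force embeddings to be thin.

*Lattices.* Hair and Sahai [HS] showed that GapSVP is NP-hard for $\gamma=m^{1/2-\varepsilon}$. Theorem 1.2 needs larger factors, for which the problem lies in $\mathrm{NP}\cap\mathrm{coNP}$ [AR].

*Upper bounds.* Section 7 draws on volume-respecting embeddings [Fei, Rao], Lipschitz light maps [CK, Dav], snowflake embeddings [Ass, NN], and the thick embeddings of Gromov and Guth [GG].

## 2 Sampling and linking lemmas

Unless stated otherwise, $\|\cdot\|$ is the maximum norm, also in the target space. This affects distortions by a factor of at most $\sqrt d$. Implicit constants may depend on $d$.

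### 2.1 From polyhedra to finite spaces

An *$\eta$-map* is a continuous map $f$ with $\|f(x)-f(y)\|\ge\|x-y\|-\eta$ for all $x,y$.

**Lemma 2.1** *Let $X$ be a subset of $K\subset\ell_\infty^M$ that comes within $\eta/4D$ of every point of $K$. If $X$ has an embedding in $\mathbb R^d$ with distortion $D$, then there is a $D$-Lipschitz $\eta$-map $K\to\mathbb R^d$.*

**Proof.** Scale the embedding to be noncontracting and $D$-Lipschitz. Extend each coordinate to a $D$-Lipschitz function on $K$, and compare $x,y$ with nearest points of $X$. □

For an instance of size $N$, our spaces $K$ consist of $N^{O(1)}$ explicit cells of bounded size and dimension at most $k$. The number $\eta>0$ is a small constant. So we can construct $X$ with $n\le N^{O(1)}D^k$ points. Taking $D=N^C$, with $C=C(d,\varepsilon)$ large, gives
$$D\ge n^{1/k-\varepsilon}.\tag{1}$$
An additional factor $\log D$ in the bound on $n$ does not affect (1).

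We build $K$ from a *static part* $Z\subset\mathbb R^d$ and *moving pieces* $M_1,\dots,M_r\subset\mathbb R^d$, all compact. Each $M_j$ has a 1-Lipschitz *thickness* $\delta_j:M_j\to[0,1]$. With $e_j$ the unit vectors of $\mathbb R^r$, put
$$K=(Z\times\{0\})\cup\bigcup_j\{(x,\delta_j(x)e_j):x\in M_j\}\subset\ell_\infty^{d+r}.\tag{2}$$

**Lemma 2.2** *Let $\varphi_j:M_j\to\mathbb R^d$ be $C$-bi-Lipschitz maps with $\|\varphi_j(x)-x\|\le C\delta_j(x)$. Suppose that $\varphi_j(x)$ always has distance at least $\delta_j(x)/C$ from $Z$ and from $\varphi_i(M_i)$, $i\ne j$. Then these maps, together with the identity on $Z$, embed $K$ with distortion bounded in terms of $C$.*

**Proof.** Within one piece, the metric of $K$ is $\|x-y\|$. Consider points of different pieces, of thicknesses $\delta,\delta'$, where static points have thickness $0$. Their distance in $K$ is $\max(\|x-y\|,\delta,\delta')$. The distance of their images is at least $\max(\delta,\delta')/C$, and it differs from $\|x-y\|$ by at most $C(\delta+\delta')$. □

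### 2.2 Anchors and tori

Let $\alpha,\beta$ be cycles in $K$ whose dimensions sum to $d-1$ and whose images under $f:K\to\mathbb R^d$ are disjoint. Their *linking number* $\mathrm{lk}_f(\alpha,\beta)$ is the degree of the map sending $(x,y)\in\alpha\times\beta$ to the direction of $f(x)-f(y)$. It is bilinear. It vanishes if one cycle bounds a chain whose image misses the image of the other. Except in Section 6, we work modulo 2.

The next lemma provides a fixed gadget, the *anchor*, that forces a linking number to be odd.

**Lemma 2.3** *Let $0\le p<k$ and $d=k+p+1$. Put $\sigma_1=[-1,1]^k\times\{0\}$ and $\sigma_2=\{0\}\times[-1,1]^{p+1}$. There are $\eta>0$ and a rational $k$-dimensional polyhedron $F$, with $\sigma_1\cup\sigma_2\subset F\subset[-1,1]^d$, such that the following holds. Let $K\supseteq F$, and let $A\subset K$ be a $k$-sphere containing $\sigma_1$, with $A\setminus\sigma_1$ at distance at least $1$ from $\sigma_2$. Then $\mathrm{lk}_f(A,\partial\sigma_2)$ is odd for every $\eta$-map $f:K\to\mathbb R^d$.*

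**Proof.** Let $L$ be the complex on $k+p+4$ vertices, one of them called $v$, whose faces are

- the sets of size at most $k+1$ not containing $v$, and
- the sets of size at most $p+2$ containing $v$.

We use the generalized van Kampen–Flores theorem in the form proved in [ST, Section "The van Kampen number"]: for every general-position PL map $L\to\mathbb R^d$, the number of crossings between images of disjoint faces is odd.

Fix a face $V_2\ni v$ of size $p+2$, let $V_1$ be the set of remaining vertices, and let $F_0=L\setminus\{V_2\}$. Then $F_0$ contains the $k$-sphere $S_1=\partial V_1$ and the $p$-sphere $S_2=\partial V_2$. Suppose that $f:F_0\to\mathbb R^d$ keeps disjoint faces disjoint. Perturb $f$ and extend it over $V_2$. The only crossings of disjoint faces are between $V_2$ and $S_1$, so $\mathrm{lk}_f(S_1,S_2)$ is odd.

The complex $F_0$ lies in the $k$-skeleton of $S_1*S_2$, the boundary of a $(d+1)$-polytope. A Schlegel diagram therefore embeds it linearly in $\mathbb R^d$. Place it in the open cube $(-1,1)^d$ so that a $k$-face of $S_1$ lies in $\sigma_1$ and has $0$ in its interior.

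Let $\sigma'$ be a small multiple of $\sigma_2$. Both $\partial\sigma'$ and $S_2$ link $S_1$ oddly. By Alexander duality, they cobound a polyhedral $(p+1)$-chain $W$ in the cube that avoids $S_1$. Put $F=F_0\cup W\cup\sigma_1\cup\sigma_2$. For small $\eta$,
$$1=\mathrm{lk}_f(S_1,S_2)=\mathrm{lk}_f(S_1,\partial\sigma')=\mathrm{lk}_f(A,\partial\sigma')=\mathrm{lk}_f(A,\partial\sigma_2).$$
The last three equalities hold because $W$ avoids $S_1$, the cycle $S_1+A$ avoids $\sigma'$, and the closure of $\sigma_2\setminus\sigma'$ avoids $A$. In each case the distance is a positive constant. □

We also use translated and rescaled anchors. The following is a version of the singular Borromean rings lemma of [AMSW], which treats $k=2p$.

**Lemma 2.4** *Let $p\ge1$, $k\ge2p$ and $d=k+p+1$. Let $A,B$ be $k$-spheres, and let $T=S^p\times S^p$ have factors $a,b$. If $f$ maps $A,B,T$ to pairwise disjoint sets in $\mathbb R^d$, then*
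$$\mathrm{lk}_f(A,a)\,\mathrm{lk}_f(B,b)\equiv\mathrm{lk}_f(A,b)\,\mathrm{lk}_f(B,a)\pmod 2.$$

**Proof.** On the space of triples of distinct points of $\mathbb R^d$, let $\omega_{ij}$ be the pullback of the generator of $H^{d-1}(S^{d-1};\mathbb Z_2)$ under the direction of $x_i-x_j$. These classes satisfy the Arnold relation $\omega_{12}\omega_{13}+\omega_{12}\omega_{23}+\omega_{13}\omega_{23}=0$ [Coh]. Pull it back to $A\times B\times T$.

Since $k<d-1<2k$, we have $H^{d-1}(A\times B)=0$, so $\omega_{12}=0$. Since $\dim T<d-1$, we have $\omega_{13}=[A]\times\lambda_A$ and $\omega_{23}=[B]\times\lambda_B$. Here $[A],[B]$ are the top cohomology classes, and $\lambda_A,\lambda_B\in H^p(T)$ record the linking numbers with $A$ and $B$. Hence $\lambda_A\lambda_B=0$, which is the claim. □

## 3 Hardness in dimensions 4 and higher

Let $d\ge4$, $k=\lceil2(d-1)/3\rceil$ and $p=d-1-k$. Then $p\ge1$ and $2p\le k$. We reduce from 3-SAT. Number the variables $v=1,2,\dots$ and the clauses $c=1,2,\dots$, and let $N$ be ten times one more than their total number.

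**The construction.** Every variable and every clause has a *gadget* in $\mathbb R^3$. It consists of discs, called *pages*, that share a boundary segment, the *spine*.

- Variable $v$ has spine $[0,N]\times\{10v\}\times\{0\}$. Its pages are $[0,N]\times[10v-3,10v]\times\{0\}$ and $[0,N]\times[10v,10v+3]\times\{0\}$, one for each truth value.
- Clause $c$ has spine $\{10c\}\times[0,N]\times\{2\}$, and a page for each of its literals, indexed by $i\in\{-1,0,1\}$. To obtain page $i$, sweep the path $(10c,2)\to(10c+i,2)\to(10c+i,1)$ of the $(x_1,x_3)$-plane along $x_2\in[0,N]$, and add the tab $\{10c+i\}\times J\times[-1,1]$. Here $J$ is the middle third of the $x_2$-range of the variable page that falsifies the literal. We say that these two pages *conflict*.

Pages of different gadgets meet only if they conflict. In that case the boundary of the clause page pierces the interior of the variable page twice. Any two pages of one gadget are related by an $O(1)$-bi-Lipschitz homeomorphism that fixes the spine and moves points by $O(1)$.

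Now thicken a variable page $R$ and a clause page $R'$ to the $(k+1)$-discs
$$R\times\{0\}^{p-1}\times[-1,1]^{p-1}\times[-1,1]^{k-p},\qquad R'\times[-1,1]^{p-1}\times\{0\}^{p-1}\times[-2,2]^{k-p}$$
in $\mathbb R^d$. The boundary $A_{G,j}$ of the thickened $j$th page of gadget $G$ is a $k$-sphere, which we call a *position* of $G$. The positions of $G$ meet exactly in the thickened spine $E_G$, a $k$-disc. Conflicting positions meet transversally, in two copies of $\partial[-1,1]^{k-p}$. This intersection has codimension $p+1\ge2$ in each of them.

Let $M$ be the union of all the open discs $A_{G,j}\setminus E_G$. Take the cubical grid of mesh $1/4$ in a box containing all positions well inside it, and let $\mathcal T$ be its barycentric subdivision. For a union $Y$ of open grid cubes, let $Y^*$ be the subcomplex of $\mathcal T$ induced by the barycenters outside $Y$. It is disjoint from $Y$.

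The static part $Z$ consists of the $k$-skeleton of $M^*$, which contains every $E_G$, and of one anchor per gadget. The anchor of $G$ is centered at the barycenter of a $k$-cube in the middle of $E_G$. It is scaled by $1/8$, so that $\sigma_1$ is this cube and $\sigma_2$ is its dual cube.

The moving piece of $G$ is the closure of $A_{G,j}\setminus E_G$ for one fixed $j$, with thickness $\min(1,\mathrm{dist}(x,E_G))$. Define $K$ by (2). Let $A_G\subset K$ be the sphere formed by $E_G$ and this piece.

**Satisfiable instances.** A satisfying assignment selects one position per gadget, with no conflict. Map each moving piece onto the selected position, using the homeomorphisms between pages.

Selected positions are disjoint subcomplexes of the grid, so their distances are at least $1/4$. A position of $G$ and $M^*$ are subcomplexes of $\mathcal T$ that meet only in $E_G$. As $\mathcal T$ is periodic, a point $y$ of the position has distance $\Omega(\min(1,\mathrm{dist}(y,E_G)))$ from $M^*$. The anchors are at distance $\Omega(1)$ from $M$. So Lemma 2.2 gives distortion $O(1)$.

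**An $\eta$-map implies satisfiability.** Let $f:K\to\mathbb R^d$ be an $\eta$-map. Fix $G$ and put $Y=M\cup E_G$. The $k$-skeleton of $Y^*$ lies in $K$, at distance $\Omega(1)$ from $A_G$. Since $p+1\le k$, the function $\mathrm{lk}_f(A_G,\cdot)$ is a linear functional on $H_p(Y^*;\mathbb Z_2)$.

Let $Y'\subset Y$ be the subcomplex of $\mathcal T$ induced by the barycenters in $Y$. Its complement in the box deformation retracts onto $Y^*$. By Alexander duality, our functional is therefore the ordinary linking number with a $k$-cycle $z_G$ supported in $Y$.

Each open disc $A_{G',j}\setminus E_{G'}$ remains connected after its intersections with other positions are removed. So $z_G$ contains all of it or none of it. For $G'\ne G$ it contains none, because the support of $z_G$ is closed and $Y$ misses $\partial E_{G'}$. Hence
$$z_G=\sum_j z_{G,j}A_{G,j},\qquad z_{G,j}\in\mathbb Z_2.$$
The sphere $\partial\sigma_2$ of the anchor of $G$ lies in $Y^*$ and links every position of $G$ once. Lemma 2.3 gives $\sum_jz_{G,j}=1$.

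Now let $A_{G,j}$ and $A_{G',j'}$ conflict. Choose a top-dimensional grid cube of their intersection, away from its corners. Near this cube the two positions are coordinate planes. Its dual cube is a product of two $(p+1)$-cubes, one normal to each position.

The product $T$ of the boundaries of these two cubes has dimension $2p\le k$. It lies in both $(M\cup E_G)^*$ and $(M\cup E_{G'})^*$. One factor of $T$ links only the position $A_{G,j}$, and the other links only $A_{G',j'}$. Lemma 2.4, applied to $A_G,A_{G'},T$, gives $z_{G,j}z_{G',j'}=0$.

Select in each gadget a position with $z_{G,j}=1$. No two selected positions conflict, so the formula is satisfiable. With Lemma 2.1 and (1), this proves Theorem 1.1(i) for $d\ge4$. □

## 4 Hardness in dimension 3

We reduce from the NP-complete problem of 2-coloring a set of variables so that no triple from a given list is monochromatic [Sch]. Each triple is represented by three sheets, and the colors determine their vertical order. Let $N$ be the size of the instance, let $\eta$ be a small constant, and put $\tau=\eta/D$.

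**The construction.** We work over the plane $x_3=0$. Triple $c$ has the square $Q_c=[30c,30c+20]\times[0,20]$, with marked points $z_{c,i}=(30c+3i,10)$, $1\le i\le5$. On $Q_c$, let $\delta(x)$ be the minimum of $1$ and the distance from $x$ to the boundary and the marked points. For $i=1,2,3$ put $b_i(x)=\max(0,\tau-\|x-z_{c,i}\|)$. Indices of sheets are taken modulo 3.

There are two kinds of moving pieces.

- *Sheet $i$* of triple $c$ is $Q_c$ with the open $\tau$-ball about $z_{c,i+1}$ removed. Its thickness is $\delta+b_i$.
- The *wire* of variable $v$ is a tree. Its trunk starts at the root $(0,-10v)$ and runs to the right as far as its last branch. A branch parallel to the $x_2$-axis leads to $z_{c,i}$ whenever $v$ is the $i$th variable of triple $c$. Its thickness is the minimum of $1$ and the distance to its leaves, including the root.

Thus at $z_{c,i}$ the wire touches sheet $i+1$, sheet $i$ is at distance $\tau$, and sheet $i+2$ has a puncture.

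For a sufficiently large $R=O(N)$, the static part consists of

- the *base*, which is the boundary of $[-R,R]^2\times[-6,0]$ with the interiors of the $Q_c$ removed;
- the squares $P^\pm=[-R+1,R-1]^2\times\{\pm5\}$;
- an anchor, with $k=2$ and $p=0$, centered at $(-10,10,0)$; and
- vertical segments from $P^-$ to $P^+$ through the center of the anchor and through all $z_{c,4}$ and $z_{c,5}$.

Define $K$ by (2). Let $\overline K$ be the same space with the punctures filled in.

For $x\in K$, let $r(x)$ be its distance to the points $z_{c,i}$ with $i\le3$, truncated to the interval $[\tau,1]$. Choose $X\subset K$ containing these points and coming within $\eta r(x)/D$ of every $x\in K$. There are $O(\log D)$ dyadic scales, so $N^{O(1)}D^2\log D$ points suffice.

**Colorable instances.** Call the colors $+$ and $-$. Since triple $c$ is not monochromatic, there is a permutation $(\pi_1,\pi_2,\pi_3)$ of $(-1,0,1)$ such that $\pi_{i+1}>\pi_i$ exactly when its $i$th variable has color $+$. Raise sheet $i$ to height
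$$\pi_i\delta+(\pi_i-\pi_{i+1})b_i.$$
Raise each wire to $\pm2$ times its thickness, according to its color. Where a branch crosses another trunk, increase the absolute height of the branch gradually to $3$.

All height functions are $O(1)$-Lipschitz, even across the punctures. Wherever two pieces lie over the same point, their heights differ by at least the larger thickness. Indeed, this is clear outside the $\tau$-balls. In the ball about $z_{c,i}$, sheet $i+2$ is absent, and the wire and sheet $i$ lie on opposite sides of sheet $i+1$. Lemma 2.2 now gives distortion $O(1)$.

**$D$-embeddability implies colorability.** Extend a noncontracting $D$-Lipschitz embedding of $X$ to a $D$-Lipschitz map $f$ on $\overline K$. As in Lemma 2.1, $f$ is an $O(\eta)$-map. For $x,y\in K$ it satisfies the finer estimate
$$\|f(x)-f(y)\|\ge\|x-y\|-O(\eta)(r(x)+r(y)).\tag{3}$$

The base and one filled sheet from each triple form a sphere $S$. For $y\notin f(S)$, let $\lambda_S(y)\in\mathbb Z_2$ be the winding number of $f|_S$ about $y$, normalized to be $0$ on $f(P^+)$. By Lemma 2.3, it equals $1$ on $f(P^-)$.

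Color $v$ by the value of $\lambda_S$ on the image of its trunk, away from the root. This does not depend on $S$. For if $S'$ is another such sphere, the cycle $S+S'$ consists of sheets, and the trunk is joined to $P^+$ through its root and the base, far from all sheets.

Suppose that all three variables of triple $c$ get the same color $o$. Let $S_1,S_2,S_3$ be spheres that use sheets $1,2,3$ of this triple and agree elsewhere, and write $\lambda_i=\lambda_{S_i}$. The *main part* of a sheet is the connected part where $\delta\ge1/2$.

Follow the wire of the $i$th variable from its trunk to $z_{c,i}$, and continue along sheet $i+1$ to its main part. Every point $x$ of this path has distance $\Omega(r(x))$ from $S_i$, and distance $\Omega(1)$ from the filled punctures of $S_i$. By (3), the image of the path misses $f(S_i)$. Thus
$$\lambda_i=o\quad\text{on the image of the main part of sheet }i+1.\tag{4}$$

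Let $C_0$ consist of the common part of the three spheres and of the parts of the three sheets within $1/2$ of $\partial Q_c$. For $1\le t\le5$, let $C_t$ consist of the parts of the filled sheets within $1/2$ of $z_{c,t}$. The compact sets $f(C_t)$ are pairwise disjoint. None of them separates $f(P^+)$ from $f(P^-)$, since each $C_t$ is far from one of the vertical segments through $z_{c,4}$ and $z_{c,5}$. By the Mayer–Vietoris sequence, their union does not separate these sets either.

Put $\Omega=\mathbb R^3\setminus\bigcup_tf(C_t)$. Consider the set of points of $\Omega$ at which all three $\lambda_i$ are defined and differ from $o$. It is open. It is also closed in $\Omega$: a point of $\Omega$ at which some $\lambda_i$ is undefined lies in the image of a main part, and by (4) it has a neighborhood disjoint from our set. But the set contains exactly one of $f(P^+)$ and $f(P^-)$, a contradiction.

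Together with (1) for $k=2$, this completes the proof of Theorem 1.1(i). □

## 5 Hardness in the plane

An instance of NON-BETWEENNESS is a list of $s$ triples $(i,j,k)$ of distinct elements of $\{1,\dots,m\}$. It asks for a linear order in which, for each triple, $i$ is not between $j$ and $k$. This is NP-complete [Opa, MS].

**The construction.** Put $N=10(s+m+1)$, let $\Delta$ be a large power of $N$, and put $D=\Delta^2/100$. For the $c$th triple $(i,j,k)$ and $0\le\ell\le m$, define
$$a_{c,\ell}=\begin{cases}1&\ell\in\{0,i\},\\ \Delta^{-2}&\ell\in\{j,k\},\\ \Delta^{-1}&\text{otherwise,}\end{cases}\qquad h_\ell(t)=\min\Big\{1,\,t,\,N-t,\,\min_c\big(|t-10c|+a_{c,\ell}\big)\Big\}.$$
Let $K\subset\ell_\infty^{m+2}$ be the union of the curves $t\mapsto(t,h_\ell(t)e_\ell)$, $0\le t\le N$.

Sample curve $\ell$ at all integers, with steps of order $h_\ell(t)/D$ on $[1,N-1]$ and of order $1/D$ elsewhere. Each step is at most $1/100$ of this quantity at both of its endpoints. The resulting space $X$ has $D\le n\le N^{O(1)}D\log D$.

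**Consistent instances.** Take a valid order and put $0$ first. Let $y_0=0$. If $\ell'$ immediately follows $\ell$, let $y_{\ell'}=y_\ell+\max(h_\ell,h_{\ell'})$. Each $y_\ell$ is $m$-Lipschitz.

Two values $h_\ell(t)$ can differ by a factor greater than $\Delta$ only near some $t=10c$, with one index in $\{0,i\}$ and the other in $\{j,k\}$. Neither $0$ nor $i$ lies between $j$ and $k$. So for all $\ell\ne\ell'$,
$$\max(h_\ell,h_{\ell'})\le|y_\ell-y_{\ell'}|\le m\Delta\max(h_\ell,h_{\ell'}).$$
Mapping curve $\ell$ to the graph of $y_\ell$ therefore has distortion $O(m^2\Delta)$.

**$D$-embeddability implies consistency.** Take a noncontracting $D$-Lipschitz embedding of $X$, and interpolate linearly to obtain polygonal curves $\gamma_\ell$. By the choice of steps, the sets $\gamma_\ell[1,N-1]$ are pairwise disjoint. Also, parameters differing by at least $1/2$ have different images, on the same curve or on different curves.

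The sets $U=\bigcup_\ell\gamma_\ell[0,1]$ and $U'=\bigcup_\ell\gamma_\ell[N-1,N]$ are connected and disjoint. In the image of each $\gamma_\ell$, choose a simple arc $\alpha_\ell$ from $U$ to $U'$ whose interior avoids both. These arcs are internally disjoint. Each $\alpha_\ell$ meets the connected set $\gamma_\ell[2,N-2]$, which avoids $U$, $U'$ and the other curves.

Join the ends of the arcs by a tree in $U$ and a tree in $U'$, and contract the trees. We obtain a plane graph with two vertices and $m+1$ edges. Cutting the cyclic order of its edges at $0$ gives a linear order.

Suppose that $i$ lies between $j$ and $k$ for the $c$th triple. Then a Jordan curve in $\alpha_0\cup\alpha_i\cup U\cup U'$ separates $\gamma_j(10c)$ from $\gamma_k(10c)$. These points are at distance at most $D/\Delta^2=1/100$ from each other. But they are at distance at least $1/2$ from $\gamma_0$, $\gamma_i$, $U$ and $U'$, a contradiction.

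For a large enough power $\Delta$, we have $O(m^2\Delta)\le n^{1/2+\varepsilon}$ and $D\ge n^{1-\varepsilon}$. This proves Theorem 1.1(ii). □

## 6 Proof of Theorem 1.2

For $d=3,4$ the theorem follows from Theorem 1.1, since GapSVP is in NP. So let $d\ge5$, $k=\lceil d/2\rceil\ge3$ and $q=d-k$. Then $2\le q\le k$.

A *system of size $N$* consists of at most $N$ equations $x_a+x_b=x_c$ in unknowns $x_1,\dots,x_N$.

**Lemma 6.1** *Given a GapSVP instance of dimension $m$, in polynomial time we can either solve it or construct at most $m$ systems of size $m^{O(1)}$ such that:*

(i) *If $\lambda_1\le r$, some system has a $0/1$ solution with $x_1=1$.*

(ii) *If some system has an integer solution with $x_1$ odd and all $|x_a|\le\Gamma$, then $\lambda_1\le16\sqrt m\,\Gamma r$.*

**Proof.** Norms in this proof are Euclidean. Scale so that $r=1$ and compute an LLL-reduced basis [LLL]. Its Gram–Schmidt vectors satisfy $\|b_i\|\le2^m\|b_j^*\|$ for $i\le j$. If $\|b_1\|\le1$, or if all $\|b_j^*\|>1$, the answer is known.

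Otherwise discard the basis vectors after the last $j$ with $\|b_j^*\|\le1$. This loses no lattice vector of length at most $1$. The remaining vectors have $\|b_i\|\le2^m$ and $\|b_i^*\|\ge2^{-m}$. So their matrix $B$ has least singular value at least $2^{-3m^2}$.

Let $T=4m^2$, and round $2^TB$ to an integer matrix $B'$. Its entries have $O(m^2)$ bits, and $\|B'\xi\|$ is within a factor $2$ of $2^T\|B\xi\|$ for every $\xi$.

As in [GMSS], we use that a shortest vector has an odd coefficient. For each index $i$, consider the equations $y=B'\xi$ and $\xi_i=x_1+2\zeta$. Replace each of $\zeta$, $y_j$ and $\xi_j$ ($j\neq i$) by a difference of two expansions $\sum_{l=0}^{T+1}2^lx$, with a new unknown $x$ for every digit. The resulting equations have property (i). They have property (ii) because $\xi\ne0$ and $|y_j|\le2^{T+3}\Gamma$.

It remains to put them in the required form. Write each equation as an equality of two sums of terms $2^lx$. On each side, going through $l$ in increasing order, repeatedly replace $2^lx+2^lx'$ by $2^ls+2^{l+1}c$. Here the new unknowns satisfy
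$$x=c+u,\qquad x'=c+u',\qquad s=u+u'.$$
This preserves the sum for all integer solutions, and $0/1$ values extend by $c=xx'$. After polynomially many steps, each side has at most one term of each weight. Equate corresponding terms by $s+o=s'$, where $o+o=o$, using $o$ also for missing terms. □

**The construction.** Given a system of size $N$, write $\mathbb R^d=\mathbb R^k\times\mathbb R^q$ and take $R=O(N)$ sufficiently large. Let $A$ be the boundary of $[-R-10,R+10]^k\times[-10,0]\times\{0\}^{q-1}$. The only moving piece is $M=[-R,R]^k\times\{0\}$, with thickness $\min(1,\mathrm{dist}(y,\partial M))$.

Give each unknown a *wire*, a connected subgraph of the integer grid in $[-R+2,R-2]^k$. Give each equation a grid point at which three edges end, one from the wire of each of its terms. After these points are deleted, the wires are to be connected and pairwise disjoint. Since $k\ge3$, this can be arranged by running the wires in one layer and their connections to the equations in other layers. Extend the wire of $x_1$ to a point $y_0$ with $\|y_0\|=R+5$.

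Let $Q=[-2,2]^q$, and let $Q^-,Q^+$ be its halves on the two sides of the first coordinate hyperplane. To each point $y$ of a wire edge assign a box $Q(y)$. Normally $Q(y)=Q$. On the edges of $x_a$ and $x_b$ that end at an equation $x_a+x_b=x_c$, the box shrinks linearly to $Q^-$ and $Q^+$, respectively.

Let $W$ be the union of all the sets $\{y\}\times\partial Q(y)$. It has dimension $q\le k$. The static part consists of $W$, the closure of $A\setminus M$, and an anchor scaled by $2$ with $\sigma_2=\{y_0\}\times Q$. Define $K$ by (2). We write $A$ also for the corresponding sphere in $K$. Its distance from $W$ in $K$ is at least $1$.

**A $0/1$ solution gives an embedding.** We map $M$ to the graph of a function $h:[-R,R]^k\to[-3,3]^q$. At ordinary vertices of the wire of $x_a$, put $h=0$ if $x_a=1$, and $h=3e_2$ if $x_a=0$. At an equation $x_a+x_b=x_c$, put $h=-e_1$ if $x_a=1$, $h=e_1$ if $x_b=1$, and $h=3e_2$ otherwise.

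At the two ends of any edge, $h(y)$ is either inside $Q(y)$ both times or outside both times. Since $q\ge2$, the outside of a box is connected. There are finitely many kinds of edges. So $h$ extends along the edges as an $O(1)$-Lipschitz function that keeps distance $\Omega(1)$ from $\partial Q(y)$, and that is constant on edges joining ordinary vertices.

Put $h=0$ where $\|y\|\ge R-1$; this agrees with the wire of $x_1$ because $x_1=1$. Extend $h$ to an $O(1)$-Lipschitz function. Lemma 2.2 gives distortion $O(1)$.

**An embedding gives a small integer solution.** Let $f$ be a $D$-Lipschitz $\eta$-map of $K$. Define $x_a$ as the integer $\mathrm{lk}_f(A,\{y\}\times\partial Q(y))$, for $y$ on the wire of $x_a$. By homotopy invariance this does not depend on $y$. The identity $\partial Q=\partial Q^-+\partial Q^+$ shows that all equations hold. By Lemma 2.3, $x_1$ is odd.

The map whose degree is $x_a$ is $O(D)$-Lipschitz, and its domain has dimension $d-1$ and volume $O(N^k)$. Hence $|x_a|=O(N^kD^{d-1})$.

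Choose $D=N^{O(1)}$ so that (1) holds, and sample the space $K$ of each system from Lemma 6.1. If $\lambda_1\le r$, one sample has distortion $O(1)$. If $\lambda_1>m^Cr$, for a sufficiently large $C=C(d,\varepsilon)$, every sample requires distortion greater than $D$. Theorem 1.2 follows. □

## 7 Embedding in odd dimensions

Let $d=2k-1$ with $k\ge2$, and assume that $n$ is large. In this section constants may depend on all fixed parameters. *Polylogarithmic* means bounded by $(\log n)^{O(1)}$. An *$s$-chain* is a sequence of points whose consecutive distances are at most $s$. The *$s$-components* of a set are its classes under connection by $s$-chains within the set. Balls $B(x,R)$ are closed and are taken in $X$.

### 7.1 Random maps

For a metric $\rho$ on $n$ points and $0<\theta<1$, let $\sigma$ be the shortest-path metric for the edge lengths $\rho^{1/\theta}$. Hölder's inequality gives
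$$\sigma^\theta\le\rho\le n^{1-\theta}\sigma^\theta.\tag{5}$$

The next lemma is a variant of the volume-respecting embeddings of [Fei, Rao].

**Lemma 7.1** *For every $n$-point metric space $(X,\rho)$ and fixed $m$, one can sample a random 1-Lipschitz map $g:X\to\mathbb R^m$ with the following property. For every fixed $h:X\to\mathbb R^m$, all distinct $x_0,\dots,x_p$ and every $s>0$,*
$$\Pr\big[\|(g+h)(x_i)-(g+h)(x_0)\|\le s\text{ for all }i\big]\le\prod_{i=1}^p\left(\frac{\lambda s}{\rho(x_i,\{x_0,\dots,x_{i-1}\})}\right)^m,$$
*where $1\le\lambda=O(\log^3n)$.*

**Proof.** Take $\theta=1-1/\log_2n$ in (5), so that $\sigma^\theta\le\rho\le2\sigma^\theta$.

For a scale $r$, partition $X$ into clusters of $\sigma$-diameter at most $4r\log_2n$, with $O(\log n)$ colors, so that clusters of one color are more than $2r$ apart. The usual ball growing [AP] does this. Among the available points, grow a ball in steps of $2r$ until a step at most doubles its size. Make the ball before that step a cluster, and postpone the last shell to the next color. Each color covers at least half of the points still uncovered.

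For each distance $t$ of $\sigma$, use as a scale the largest power of two $r\le t/(6\log_2n)$. Put
$$g(x)=c\sum_r r^{\theta-1}\sum_{C\text{ of scale }r}\max(0,r-\sigma(x,C))\,\xi_C,$$
where the $\xi_C$ are independent and uniform in $[-1,1]^m$. One color at scale $r$ changes the inner sum between $x$ and $y$ by at most $2\min(r,\sigma(x,y))$. So $g$ is 1-Lipschitz for a suitable $c=\Theta(1/\log^2n)$.

Let $S=\{x_0,\dots,x_{i-1}\}$. Take the scale belonging to $t=\sigma(x_i,S)$, and the cluster $C\ni x_i$ of that scale. The vector $\xi_C$ does not influence $g|_S$. Its coefficient in $g(x_i)$ is $cr^\theta=\Omega(\rho(x_i,S)/\log^3n)$. Conditioning on all other vectors bounds the $i$th conditional probability as claimed. □

**Lemma 7.2** *Let $g$ be as above, with $m=k-1$. There is a polylogarithmic $\Lambda$ such that, with probability at least $1-1/n$, the following holds for all distinct $x,y$ and $R=\rho(x,y)/24$. If $u\le R/(\Lambda|B(x,R)|^{1/k})$, then every $u$-chain that starts at $x$ and whose $g$-values are within $2u$ of $g(x)$ stays in $B(x,R)$.*

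**Proof.** Put $p=\lceil4\log_2n\rceil$ and $\Lambda=8\lambda p$. Fix $x$ and $R$. It suffices to treat the largest allowed $u$. Consider the $p$ annuli
$$\{z:(2i-1)R/2p\le\rho(x,z)\le 2iR/2p\},\qquad 1\le i\le p.$$
They are at distance at least $R/2p$ from each other and from $x$. A chain that leaves the ball has at least $R/(4pu)$ points in each of them.

Count the $p$-tuples with one point in each annulus and all $g$-values within $2u$ of $g(x)$. Such a chain yields at least $(R/4pu)^p$ of them. By Lemma 7.1, their expected number is at most $\big(|B(x,R)|(4\lambda pu/R)^{k-1}\big)^p$. Markov's inequality bounds the probability of such a chain by
$$\big(|B(x,R)|(4\lambda pu/R)^k\big)^p\le2^{-p}.$$
Take a union bound over $x$ and $y$. □

### 7.2 Lowering the dimension of the metric

**Proposition 7.3** *Fix $1\le\beta<k$ and $0<\eta<1/2$, and put $\alpha=k-1+\beta$. Given $(X,\rho)$, one can construct in randomized polynomial time a metric $e$ on $X$ and a map $g:X\to\mathbb R^{k-1}$ such that:*

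(a) *$n^{-1/\beta-\eta}\rho\le e\le\rho$.*

(b) *The map $g$ is 1-Lipschitz for $e$. Every $s$-chain of $(X,e)$ whose $g$-image has diameter at most $s$ has $e$-diameter at most $2s$.*

(c) *For $t\ge1$, every set of $e$-diameter at most $ts$ is a union of at most $At^\alpha$ sets of $e$-diameter at most $s$, where $A$ is polylogarithmic.*

**Proof.** By Matoušek's upper bound, at the cost of a factor $n^{\eta/2}$ we may assume that $X\subset\ell_\infty^M$ for a constant $M$. Take $g$ from Lemma 7.2, and put $L=\lceil n^{\eta/4}\rceil$.

For each $a\in\{0,1/3\}^M$, the cubes $4^i(z+a+[0,1)^M)$, with $i\in\mathbb Z$ and $z\in\mathbb Z^M$, form a nested *system*. For every point $x$ and side $r=4^i$, a cube of side $r$ in one of the systems contains the open ball of radius $r/6$ about $x$. Give each cube $F$ the weight
$$w(F)=(|F\cap X|/n)^{1/\beta}.$$

A *window* is a pair $W=(u,z)$, where $u$ is an integer power of $L$ and $z\in u\mathbb Z^{k-1}$. Put $\psi_W(x)=\max(0,u-\|g(x)-z\|)$. If $\psi_W(x)>0$, let $P_W(x)$ be the $u$-component of $x$ in $\{\psi_W>0\}$, with respect to $\rho$. A cube is *admissible* for $W$ if its side lies in $[u,n^5u]$. For admissible $F$, define
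$$\phi_{W,F}(x)=\begin{cases}w(F)\psi_W(x)&\text{if }\psi_W(x)>0\text{ and }P_W(x)\subseteq F,\\0&\text{otherwise,}\end{cases}$$
and put
$$e(x,y)=\max\Big(\|g(x)-g(y)\|,\ \sup_{W,F}|\phi_{W,F}(x)-\phi_{W,F}(y)|\Big).$$

*Proof of (a).* We have $0\le\phi_{W,F}\le u$. If $\rho(x,y)\le u$, then either $P_W(x)=P_W(y)$ or $\psi_W$ vanishes at one of the two points. In both cases $\phi_{W,F}$ changes by at most $\|g(x)-g(y)\|$. Hence $e\le\rho$.

For the lower bound, put $R=\rho(x,y)/24$. Choose a cube $F\supseteq B(x,R)$ with side in $(\rho(x,y)/4,\rho(x,y)]$. Then $y\notin F$. Let $u$ be the largest power of $L$ not exceeding $R/(\Lambda|F\cap X|^{1/k})$, and choose $W=(u,z)$ with $\psi_W(x)\ge u/2$. The cube $F$ is admissible for $W$, and Lemma 7.2 gives $P_W(x)\subseteq F$. Since $\beta<k$,
$$e(x,y)\ge w(F)\,u/2\ge n^{-1/\beta}R/(2L\Lambda).$$
This proves (a). It also shows that only windows with $\rho(x,y)/n^2\le u\le\rho(x,y)$ matter for $e(x,y)$, so $e$ can be computed in polynomial time.

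*Proof of (b).* Along the chain, $w(F)\psi_W$ varies by at most $s$. Suppose that two consecutive points fall into different cases of the definition of $\phi_{W,F}$. Then $w(F)\psi_W\le s$ at one of them, and so $\phi_{W,F}\le2s$ on the whole chain. If there is no such pair, $\phi_{W,F}$ varies by at most $s$.

*Proof of (c).* We may assume $t\le n$, and it suffices to produce sets of diameter at most $2s$. First split the given set into $O(t^{k-1})$ parts whose $g$-images have diameter at most $s$. Fix a part $Y$ and a point $y_0\in Y$, and put $a_W=\psi_W(y_0)$. On $Y$ we have $|\psi_W-a_W|\le s$. By (a), the $\rho$-diameter of $Y$ is less than $n^3s$.

If $a_W\le s$, then $\phi_{W,F}\le2s$ on $Y$. If $a_W>s$ and $u\ge n^3s$, then $Y$ lies in one component, and $\phi_{W,F}$ varies by at most $s$ on $Y$. Call all other windows *relevant*. They have $s<u<n^3s$, so by the choice of $L$ there are $O(1)$ of them. Their admissible cubes have $O(\log n)$ different sides.

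Let $W$ be relevant and $F$ admissible. If $w(F)a_W\le s$, then $\phi_{W,F}\le2s$ on $Y$. Since $Y$ has $e$-diameter at most $ts$, we also have:
$$\text{if }w(F)a_W>2ts,\text{ then }P_W(y)\subseteq F\text{ holds for all }y\in Y\text{ or for none.}\tag{6}$$
Define the *address* of $y\in Y$ as the set of pairs $(W,F)$, with $W$ relevant and $F$ admissible, such that
$$P_W(y)\subseteq F\qquad\text{and}\qquad s<w(F)a_W\le2ts.$$
Points with equal addresses are at $e$-distance at most $2s$. It remains to count the nonempty addresses.

Let $(W,F)$ be a pair in the address of $y$ whose cube has the smallest side. Let $G\supseteq F$ be the largest admissible cube of the same system with $w(G)a_W\le2ts$. If the parent of $G$ is admissible, it contains $y_0$, by (6). If it is not, the side of $G$ exceeds the $\rho$-diameter of $Y$. In both cases there are $O(1)$ possibilities for $G$ of each side.

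Next,
$$\frac{|F\cap X|}{|G\cap X|}=\left(\frac{w(F)}{w(G)}\right)^\beta\ge(2t)^{-\beta}.$$
So for each $G$ there are at most $(2t)^\beta$ possibilities for $F$ of each side. In total there are $O(t^\beta\log^2n)$ possibilities for $F$.

Finally, fix $F$, a relevant window $W'$ and a system. The cubes of this system that occur with $W'$ in the address are determined by the smallest of them: they are its admissible ancestors of weight at most $2ts/a_{W'}$. This smallest cube meets $F$ and is no smaller than $F$, so there are $O(\log n)$ possibilities for it. There are $O(1)$ choices of window and system. Hence the number of addresses is $t^\beta(\log n)^{O(1)}$, and (c) follows. □

### 7.3 General position at every scale

**Proposition 7.4** *Suppose that $(X,e)$ and $g$ satisfy (b) and (c), and that $\alpha/d<\theta<1$. Then $(X,e^\theta)$ embeds in $\mathbb R^d$ with polylogarithmic distortion, in randomized polynomial time.*

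**Proof.** *Covers.* For $r>0$, take $k$ grids of open cubes of side $r/2$ in $\mathbb R^{k-1}$, shifted along the diagonal by multiples of $r/2k$. Every point is at distance at least $r/4k$ from the walls of one of the grids.

Let $\mathcal U_r$ be the family of $(r/2)$-components, in the metric $e$, of the preimages of these cubes under $g$. By (b), its members have diameter at most $r$. Each point lies in at most $k$ members, and a set of diameter at most $r/2$ meets $O(1)$ members.

For a member $U$, take the function that equals the distance from $g(x)$ to the boundary of its cube when $x\in U$, and is zero otherwise. It is 1-Lipschitz. Normalizing these functions gives a partition of unity $(\varphi_U)$ with
$$\sum_U|\varphi_U(x)-\varphi_U(y)|=O(e(x,y)/r).\tag{7}$$

*The induction.* We will specify polylogarithmic parameters $Q$, then $1/\delta\ge1$, then $L\ge2$. Put $r_j=\mathrm{diam}(X)L^{-j}$ and $s_j=r_j^\theta$. Starting from $f_{-1}=f_0=0$, we construct maps $f_j:X\to\mathbb R^d$ such that

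1. $\|f_j(x)-f_j(y)\|\ge\delta s_j$ whenever $e(x,y)>r_j$;
2. $\|f_j(x)-f_j(y)\|\le s_{j+1}$ whenever $e(x,y)\le2r_{j+1}$;
3. $\|f_j(x)-f_{j-1}(x)\|\le\delta s_{j-1}/8$ for all $x$.

We require that $L^{1-\theta}$ exceed a large constant, and that
$$\delta L^\theta\ge64,\qquad L^{\theta d-\alpha}\ge\delta^{-d}.\tag{8}$$
For step $j\ge1$, write $r=r_j$, $s=s_j$ and $T=\delta s_{j-1}/16$. Then $T\ge4s$.

*Spreading the points.* Apply Lemma 7.1 to the metric $\rho'=\min(e^\theta,T)$, with $m=d$. Translate the resulting map $h$ so that $\|h\|\le T$, and put $f'=f_{j-1}+h$. Let $\mathcal N$ be a maximal subset of $X$ with all distances greater than $r/4$.

We claim that, with high probability, for each $x\in\mathcal N$ at most $Q$ other points $y\in\mathcal N$ have $\|f'(x)-f'(y)\|\le15s$. By property 1 of $f_{j-1}$, all such $y$ lie in $\mathcal N'=\mathcal N\cap B(x,r_{j-1})$. For any $y\in\mathcal N'$, (c) and (8) give
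$$\sum_{y'\in\mathcal N'\setminus\{y\}}\left(\frac{s}{\rho'(y,y')}\right)^d\le O(A)\sum_{i\ge0}2^{i(\alpha-\theta d)}+O(A)\,L^\alpha(\delta L^\theta)^{-d}=O(A).$$
Sum the bound of Lemma 7.1 over one point at a time. The expected number of ordered $p$-tuples of such points $y$ is then at most $p!\,H^p$, where $H=O(A\lambda^d)$ and $H\ge1$.

If there are at least $Q\ge p$ such points, there are at least $p!\,(Q/p)^p$ tuples. Taking $p=\lceil4\log_2n\rceil$ and $Q=\lceil2pH\rceil$ proves the claim. Note that $Q$ does not depend on $\delta$ or $L$. We resample $h$ until the claim holds.

*Putting the cover in general position.* For each $U\in\mathcal U_r$, choose $x_U\in\mathcal N$ within $r/4$ of $U$. Each point of $\mathcal N$ is chosen $O(1)$ times. By property 2 of $f_{j-1}$, we have $\|f'(x)-f'(y)\|\le3s$ whenever $e(x,y)\le2r$. In particular, this holds for $x\in U$ and $y=x_U$.

Call $U,U'$ *neighbors* if $\|f'(x_U)-f'(x_{U'})\|\le15s$. Each member has $O(Q)$ neighbors. Choose points $v_U$, one at a time, within $s$ of $f'(x_U)$. Require $v_U$ to be at distance at least $\gamma s$ from the affine hull of any $d$ or fewer points already chosen for its neighbors. For a suitable $\gamma=\Theta(Q^{-d})$, the forbidden set occupies at most half of the available volume. Define
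$$f_j(x)=\sum_U\varphi_U(x)v_U.$$

Then $\|f_j-f'\|\le4s\le T$, which gives property 3.

For property 2, let $e(x,y)\le2r/L$. All the points $v_U$ that contribute to $f_j(x)$ or $f_j(y)$ are within $7s$ of $f'(x)$. By (7), $\|f_j(x)-f_j(y)\|=O(s/L)$, and this is at most $sL^{-\theta}=s_{j+1}$.

For property 1, let $e(x,y)>r$. If $\|f'(x)-f'(y)\|>9s$, then $\|f_j(x)-f_j(y)\|>s$. Otherwise the members containing $x$ or $y$ are pairwise neighbors. None contains both points, and there are at most $2k=d+1$ of them.

Their points $v_U$ span a simplex of diameter $O(s)$ and of some dimension $l\le d$. By the order in which they were chosen, its volume is $\Omega((\gamma s)^l)$. So all its altitudes are $\Omega(\gamma^ds)$. Now $f_j(x)-f_j(y)=\sum c_Uv_U$, where $\sum c_U=0$ and some $|c_U|\ge1/k$. Its norm is therefore $\Omega(\gamma^ds)$. Property 1 holds with $\delta=\Theta(Q^{-d^2})$.

*Conclusion.* Stop when $r_j$ is less than the smallest distance, and let $f$ be the last map. Property 3 gives $\|f-f_j\|\le\delta s_j/4$ for all $j$. Let $r_j<e(x,y)\le r_{j-1}$. Property 1 of $f_j$ and property 2 of $f_{j-2}$ give
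$$\delta s_j/2\le\|f(x)-f(y)\|\le s_{j-2}.$$
Thus the distortion of $f$ on $(X,e^\theta)$ is at most $2L^3/\delta$. The number of steps, and the precision needed in each, are polynomial in the length of the input. □

**Proof of Theorem 1.3.** Choose $\beta<k$ close to $k$, and choose $\eta$ small. Then $\alpha=k-1+\beta<d$, so we can choose $\theta\in(\alpha/d,1)$ close to $1$.

Replace $\rho$ by $\sigma^\theta$ as in (5). Apply Proposition 7.3 to $\sigma$, and embed the resulting space $(X,e^\theta)$ by Proposition 7.4. The total distortion is at most
$$n^{1-\theta}\cdot n^{1/\beta+\eta}\cdot(\log n)^{O(1)}=O(n^{1/k+\varepsilon}).\qquad□$$

## References

[Alk] E. Alkin. Hardness of almost embedding simplicial complexes in $\mathbb R^d$, II. arXiv:2206.13486.

[AMSW] S. Avvakumov, I. Mabillard, A. Skopenkov, U. Wagner. Eliminating higher-multiplicity intersections, III. Codimension 2. *Israel J. Math.*, 2021.

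[AP] B. Awerbuch, D. Peleg. Sparse partitions. FOCS 1990.

[AR] D. Aharonov, O. Regev. Lattice problems in NP ∩ coNP. *J. ACM*, 2005.

[Ass] P. Assouad. Plongements lipschitziens dans $\mathbb R^n$. *Bull. Soc. Math. France* 111, 1983.

[BCIS] M. Bădoiu, J. Chuzhoy, P. Indyk, A. Sidiropoulos. Low-distortion embeddings of general metrics into the line. STOC 2005.

[CK] J. Cheeger, B. Kleiner. Realization of metric spaces as inverse limits, and bilipschitz embedding in $L_1$. arXiv:1110.2406.

[Coh] F. R. Cohen. The homology of $\mathcal C_{n+1}$-spaces, $n\ge0$. In *Lecture Notes in Math.* 533, 1976.

[Dav] G. C. David. A non-injective Assouad-type theorem with sharp dimension. arXiv:2301.06467.

[ESZ] J. Edmonds, A. Sidiropoulos, A. Zouzias. Inapproximability for planar embedding problems. SODA 2010.

[Fei] U. Feige. Approximating the bandwidth via volume respecting embeddings. *J. Comput. System Sci.*, 2000.

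[FK] M. Freedman, V. Krushkal. Geometric complexity of embeddings in $\mathbb R^d$. arXiv:1311.2667.

[GG] M. Gromov, L. Guth. Generalizations of the Kolmogorov–Barzdin embedding estimates. *Duke Math. J.*, 2012.

[GMSS] O. Goldreich, D. Micciancio, S. Safra, J.-P. Seifert. Approximating shortest lattice vectors is not harder than approximating closest lattice vectors. *Inform. Process. Lett.*, 1999.

[HS] I. M. Hair, A. Sahai. Resolving the hardness of approximation factor for the Euclidean shortest vector problem and more. arXiv:2612.12869.

[LLL] A. K. Lenstra, H. W. Lenstra, L. Lovász. Factoring polynomials with rational coefficients. *Math. Ann.*, 1982.

[Mat] J. Matoušek. Bi-Lipschitz embeddings into low-dimensional Euclidean spaces. *Comment. Math. Univ. Carolin.* 31, 589–600, 1990.

[MS] J. Matoušek, A. Sidiropoulos. Inapproximability for metric embeddings into $\mathbb R^d$. *Trans. Amer. Math. Soc.* 362, 6341–6365, 2010.

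[MTW] J. Matoušek, M. Tancer, U. Wagner. Hardness of embedding simplicial complexes in $\mathbb R^d$. *J. Eur. Math. Soc.* 13, 259–295, 2011.

[NN] A. Naor, O. Neiman. Assouad's theorem with dimension independent of the snowflaking. arXiv:1012.2307.

[Opa] J. Opatrny. Total ordering problem. *SIAM J. Comput.*, 1979.

[Rao] S. Rao. Small distortion and volume preserving embeddings for planar and Euclidean metrics. SoCG 1999.

[Sch] T. J. Schaefer. The complexity of satisfiability problems. STOC 1978.

[ST] A. Skopenkov, M. Tancer. Hardness of almost embedding simplicial complexes in $\mathbb R^d$. arXiv:1703.06305.
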